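\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CP}{\mathbf{P}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\Gr}{\operatorname{Gr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Littlewood--Offord for eigenvalues]{The Littlewood--Offord problem for eigenvalues of symmetric matrices}
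\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A basic question about matrices with Bernoulli disorder is how likely a prescribed number is to be an eigenvalue. The usual argument, based on Sperner's theorem, needs control of the position of the eigenvalue in the spectrum. We show that no such control is necessary. For every complex symmetric $n\times n$ matrix with independent random signs added to its diagonal, a prescribed number has a one-dimensional eigenspace spanned by a nowhere vanishing vector with probability at most $2^{-n}\binom{n}{\lfloor n/2\rfloor}$. This is exactly Erd\H{o}s's bound for random signed sums. It is sharp, and it fails for Hermitian matrices. We deduce that Bernoulli Schr\"odinger operators on large boxes in dimension $d\ge2$, with arbitrary background potential and nonzero real hopping amplitudes, are invertible with high probability. We also obtain a Wegner estimate for delocalized states at the scale $1/n$. The proof identifies the singular configurations with singular points of a quartic hypersurface, which are then counted by Hodge theory.
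\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results and background}
The \emph{Littlewood--Offord problem} \cite{LO43} asks how many of the $2^n$ sums $\pm b_1\pm\cdots\pm b_n$ of nonzero numbers can coincide. Erd\H{o}s \cite{Erd45} showed that the answer is $\binom n{\lfloor n/2\rfloor}$. We study the same question for the eigenvalues of
\begin{equation}\label{eq:diagonal}
 A+D_\xi,\qquad D_\xi=\operatorname{diag}(\xi_1,\ldots,\xi_n),
\end{equation}
where $A$ is a deterministic symmetric matrix and the $\xi_i$ are independent random signs. When $A$ is a lattice Laplacian, this is the Anderson--Bernoulli model. The problem is to bound the probability that a given number $E$ is an eigenvalue. After absorbing $E$ into $A$, this is the probability that \eqref{eq:diagonal} is singular.

Some hypothesis is needed, because an eigenvector is unaffected by the signs at the sites where it vanishes. The natural counterpart of the condition $b_i\ne0$ is that the eigenvector has no zeros, or few. We prove that this suffices, for every $A$.

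We work with a slightly more general model. Let $M$ be a complex $r\times r$ matrix with $M^\T=M$, let $a_1,\ldots,a_n\in\C^r$, and put
\begin{equation}\label{eq:model}
 M(\xi)=M+\sum_{i=1}^n\xi_i\,a_ia_i^\T .
\end{equation}
A \emph{zero} of $u\in\C^r$ is an index $i$ with $a_i^\T u=0$. Taking the $a_i$ to be the standard basis gives \eqref{eq:diagonal}, with the usual meaning of a zero. Other choices give graph Laplacians with random conductances and randomly weighted covariance matrices.

\begin{theorem}\label{thm:main}
For all $n,r\ge1$ and all $M,a_1,\ldots,a_n$ as above, there are at most $\binom n{\lfloor n/2\rfloor}$ vectors $\xi\in\{\pm1\}^n$ such that $\ker M(\xi)$ is spanned by a single vector with no zeros.
\end{theorem}

For $r=1$ this is Erd\H{o}s's theorem, with $b_i=a_i^2$. The bound is also attained by matrices of the form \eqref{eq:diagonal}. At the cost of a logarithm, we can allow kernels of any dimension, vectors with $o(n)$ zeros, and general distributions.

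\begin{theorem}\label{thm:general}
There is an absolute constant $C$ with the following property. Let $\rho>0$, and let $\xi_1,\ldots,\xi_n$ be independent complex random variables with $\P[\xi_i=z]\le1-\rho$ for all $i$ and all $z\in\C$. Let $k\ge0$ be an integer and $\nu=\rho n/(k+1)$. Then, for all $M,a_1,\ldots,a_n$,
\[
 \P\bigl[\ker M(\xi)\text{ contains a vector with at most $k$ zeros}\bigr]
 \le C\,\frac{\log(2+\nu)}{\sqrt\nu}.
\]
\end{theorem}

Ganguly and Nachmias \cite{GN26} recently showed that eigenfunctions on lattice boxes have few zeros. Combining their result with Theorem~\ref{thm:general} shows that the singularity probability tends to zero for all these operators.

\begin{corollary}\label{cor:lattice}
Let $d,L\ge2$. Let $A$ be a real symmetric matrix indexed by $\{1,\ldots,L\}^d$, with arbitrary diagonal, whose off-diagonal entries are nonzero exactly at nearest-neighbor pairs. For independent uniform signs $\xi_i$, every real $\lambda\ne0$ and every $E\in\R$,
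\[
 \P\bigl[E\text{ is an eigenvalue of }A+\lambda D_\xi\bigr]\le C_d\,L^{-1/16}(\log L)^{d/2+1}.
\]
\end{corollary}

Since our bounds do not depend on the matrix, they also control eigenvalues close to $E$. The window in the next theorem has length of order $1/n$, which is the mean level spacing when $A$ and $\lambda$ are of order one.

\begin{theorem}\label{thm:wegner}
For every $0<\theta\le1/4$ and $\kappa>0$ there is $\varepsilon=\varepsilon(\theta,\kappa)>0$ with the following property. Let $n\ge1/\theta$, let $A$ be any real symmetric $n\times n$ matrix, let $\lambda>0$ and $E\in\R$, and let $\xi$ be uniform on $\{\pm1\}^n$. The probability that $A+\lambda D_\xi$ has a real unit eigenvector $u$, with eigenvalue $E'$, such that
\[
 |E'-E|\le\frac{\varepsilon\lambda}{n}
 \qquad\text{and}\qquad
 \Bigl|\Bigl\{i:|u_i|<\frac{\kappa}{\sqrt n}\Bigr\}\Bigr|\le\theta n
\]
is at most $C\sqrt\theta\,\log(1/\theta)$, where $C$ is an absolute constant.
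\end{theorem}

The condition on $u$ is a form of the no-gaps delocalization of Rudelson and Vershynin \cite{RV16}. We now compare these results with earlier work.

\smallskip
\noindent\textbf{Wegner estimates and Sperner's theorem.}
If the $\xi_i$ have a bounded density, Wegner's estimate \cite{Weg81} bounds the probability of an eigenvalue near $E$ for every self-adjoint $A$. For Bernoulli variables, Bourgain \cite{Bou04} and Bourgain and Kenig \cite{BK05} used Sperner's theorem as a substitute; see also \cite{AGKW09,DS20,LZ22}. For real $A$, the $j$-th eigenvalue of \eqref{eq:diagonal} is monotone in $\xi$. The configurations in which it equals $E$, is simple, and has a nowhere vanishing eigenvector therefore form an antichain, of probability $O(n^{-1/2})$.

One must then sum over the possible values of $j$. In the works just cited, a multiscale analysis shows that there are few of them. In general, however, the number of eigenvalues below $E$ can fluctuate on the scale $\sqrt n$, and the sum gives nothing. Theorem~\ref{thm:main} says that the union of all these antichains is no larger than a single antichain can be. Monotonicity cannot explain this. It holds equally for Hermitian $A$, where the union can be half of the cube (Appendix~\ref{app:examples}).

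\smallskip
\noindent\textbf{Singularity and polynomial anticoncentration.}
Koml\'os \cite{Kom67} proved that a matrix of independent bits is invertible with high probability. The symmetric case is due to Costello, Tao and Vu \cite{CTV06}, and the first exponential bound in that case to Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS21}. These proofs use many random entries in a row, in which the determinant is linear or quadratic. In \eqref{eq:diagonal} each row has one random entry, and the determinant has degree $n$ in the $n$ signs. The general polynomial inequality of Meka, Nguyen and Vu \cite{MNV16} is nontrivial only up to degree about $\log n/\log\log n$.

For a concrete comparison, suppose that $n\ge r$ and that any $r$ of the $a_i$ are linearly independent. A nonzero vector then has fewer than $r$ zeros. For uniform signs, Theorem~\ref{thm:general} gives
\[
 \P[\det M(\xi)=0]\le C'\sqrt{r/n}\,\log(2+n/r),
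\]
which tends to zero whenever $r=o(n)$. For real data, summing Sperner bounds over the $r$ eigenvalues stops at $r=o(\sqrt n)$.

\smallskip
\noindent\textbf{Hodge theory and singular points.}
Stanley \cite{Sta80} brought Hodge theory to the Littlewood--Offord problem through the hard Lefschetz theorem. We use a different tool, Varchenko's method \cite{Var83} for bounding the number of singular points of a projective hypersurface, in the mixed Hodge form due to Steenbrink \cite{Ste85}. We apply it to one character of a finite symmetry group. The quartics that correspond to our extremal examples belong to a family studied by Goryunov \cite{Gor94} for its large number of nodes. What is new here is the passage from singular sign configurations to such quartics, and the choice of a character that counts all configurations with the same weight.

\subsection{Proof strategy}
Suppose that $M(\xi)u=0$ and $M(\xi')u'=0$. Expanding $u^\T(M(\xi)-M(\xi'))u'$ and using symmetry, we get
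\begin{equation}\label{eq:orthogonality}
 \sum_{i=1}^n(\xi_i-\xi_i')\,(a_i^\T u)(a_i^\T u')=0 .
\end{equation}
This identity is the only property of the model that matters. It places all the kernels in one Lagrangian subspace of $\C^{2n}$. In suitable coordinates that subspace is the graph of a symmetric $n\times n$ matrix $\Gamma$, and the singular configurations correspond to the vanishing principal minors of $\Gamma$.

\smallskip
\noindent\textbf{From minors to nodes.}
Assume for now that $n$ is even, and consider the quartic hypersurface
\[
 \sum_{i,j}\Gamma_{ij}\,y_i^2y_j^2=0\qquad\text{in }\CP^{n-1}.
\]
It is invariant under the group $G=\{\pm1\}^n$ of sign changes. Each configuration counted in Theorem~\ref{thm:main} gives a $G$-orbit of singular points. The hypothesis on the kernel says precisely that these points are ordinary nodes.

\smallskip
\noindent\textbf{Counting orbits.}
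Deform the quartic to a smooth one. Each node gives a vanishing cycle. These cycles are linearly independent, and they all have the middle Hodge type in the limit. Counting all of them would be wasteful, since the orbits have very different sizes. However, every orbit contributes exactly one copy of the character $\chi(g)=\prod_ig_i$. The multiplicity of $\chi$ in the middle Hodge piece can be computed on a diagonal quartic. It is the number of monomials $\prod_{i\in J}y_i^2$ with $|J|=n/2$, which is the required binomial coefficient.

\smallskip
\noindent\textbf{Larger kernels, zeros, and approximate eigenvalues.}
A generic linear constraint lowers the dimension of every kernel by one, so the same bound holds for each fixed dimension. Revealing the signs one at a time shows that large dimensions are exponentially unlikely. To allow $k$ zeros, we freeze all signs outside a random set of about $n/(k+1)$ indices, which avoids the zeros with probability at least $1/e$. For Theorem~\ref{thm:wegner} this set has bounded size, and compactness lets us replace \eqref{eq:orthogonality} by an approximate identity.

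\subsection{Discussion of the scope of the results}
The need to control the index $j$ is a familiar limitation of the Sperner argument, but we have not seen Theorem~\ref{thm:main} conjectured in print. The logarithm in Theorem~\ref{thm:general} comes only from kernels of dimension greater than one. We do not know whether it is needed, or whether the dependence on $k$ is optimal. Theorem~\ref{thm:wegner} gives no explicit $\varepsilon$ and concerns only delocalized eigenvectors. In particular, it does not give H\"older continuity of the density of states of the Anderson--Bernoulli model. Corollary~\ref{cor:lattice} is the only result that depends on the preprint \cite{GN26}.

\smallskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:lagrangian} reduces the problem to counting principal minors, and Section~\ref{sec:hodge} carries out the count. Section~\ref{sec:applications} proves the results stated above. Appendix~\ref{app:examples} contains the examples.

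\section{The Lagrangian formulation}\label{sec:lagrangian}

In this section we restate the problem in terms that do not involve $M$, $r$ or the $a_i$. Only linear algebra is used.

\begin{definition}\label{def:lagrangian}
For $z=(x,p)\in\C^n\times\C^n$ write $z_i=(x_i,p_i)\in\C^2$, and let
\[
 \omega(z,z')=\sum_{i=1}^n(x_ip_i'-p_ix_i').
\]
A subspace is \emph{isotropic} if $\omega$ vanishes on it, and \emph{Lagrangian} if it is isotropic of dimension $n$. Every isotropic subspace lies in a Lagrangian one. A vector $z$ is \emph{full} if $z_i\ne0$ for all $i$.

For $s\in\{\pm1\}$ let $\ell_s=\{(x,sx):x\in\C\}$. For $\xi\in\{\pm1\}^n$ let $\Lambda_\xi$ be the Lagrangian subspace $\{z:z_i\in\ell_{\xi_i}\text{ for all }i\}$. Given a Lagrangian subspace $\mcL$ and an integer $c\ge1$, put
\[
 \mcA_c(\mcL)=\bigl\{\xi\in\{\pm1\}^n:\ \mcL\cap\Lambda_\xi\text{ has dimension $c$ and contains a full vector}\bigr\}.
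\]
\end{definition}

\begin{lemma}\label{lem:model}
For all $M,a_1,\ldots,a_n$ there is a Lagrangian subspace $\mcL$ such that every $\xi$ counted in Theorem~\ref{thm:main} belongs to $\mcA_1(\mcL)$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the $n\times r$ matrix with rows $a_i^\T$, so that $M(\xi)=M+\Phi^\T D_\xi\Phi$. Define
\[
 \mcL=\{(\Phi u,p):u\in\C^r,\ p\in\C^n,\ Mu+\Phi^\T p=0\}.
\]
For two such pairs we have $(\Phi u)^\T p'=-u^\T Mu'=p^\T\Phi u'$, so $\mcL$ is isotropic. Let $q$ be the rank of the block matrix $(M\ \ \Phi^\T)$. The solutions $(u,p)$ form a space of dimension $r+n-q$. On this space the map $(u,p)\mapsto(\Phi u,p)$ has kernel $(\ker M\cap\ker\Phi)\times\{0\}$, which has dimension $r-q$ because $M=M^\T$. Hence $\dim\mcL=n$. Finally,
\[
 \mcL\cap\Lambda_\xi=\{(\Phi u,D_\xi\Phi u):u\in\ker M(\xi)\},
\]
and the lemma follows.
\end{proof}

\subsection{Revealing the signs}
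The next lemma follows the dimension of a space of solutions while the signs are revealed. Related exposure arguments for Bernoulli Schr\"odinger operators appear in \cite[Section~2]{LLZ26} and \cite[Lemma~2.2]{GN26}.

\begin{lemma}\label{lem:reveal}
Let $\mcL$ be Lagrangian. There is $\xi^0\in\{\pm1\}^n$ with $\mcL\cap\Lambda_{\xi^0}=\{0\}$. Moreover,
\begin{equation}\label{eq:kraft}
 \sum_{c\ge1}2^c\,|\mcA_c(\mcL)|\le2^n .
\end{equation}
\end{lemma}

\begin{proof}
For $\xi\in\{\pm1\}^n$ and $1\le t\le n$, let
\[
 W_t=\{z\in\mcL:\ z_i\in\ell_{\xi_i}\text{ for }i<t,\ \ z_i=0\text{ for }i>t\},
 \qquad U_t=\{z_t:z\in W_t\}\subset\C^2 .
\]
These spaces depend only on $\xi_1,\ldots,\xi_{t-1}$. If $z\in W_t$, and $z'$ belongs to $W_t$ or to $\mcL\cap\Lambda_\xi$, then all terms of $\omega(z,z')$ with $i\ne t$ vanish. Since $\mcL$ is isotropic,
\begin{equation}\label{eq:one-term}
 x_tp_t'-p_tx_t'=0 .
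\end{equation}
In particular, $\dim U_t\le1$. Call $t$ a \emph{hit} if $U_t=\ell_{\xi_t}$, and a \emph{miss} if $U_t=\ell_{-\xi_t}$.

Let $K_t=\{z\in\mcL\cap\Lambda_\xi:z_i=0\text{ for }i>t\}$ for $0\le t\le n$. The map $z\mapsto z_t$ sends $K_t$ onto $U_t\cap\ell_{\xi_t}$ and has kernel $K_{t-1}$. Thus $\dim(\mcL\cap\Lambda_\xi)$ equals the number of hits. At each step at most one value of $\xi_t$ gives a hit, so we can choose the signs successively to avoid all hits. This gives $\xi^0$.

Now let $\xi$ be uniform. Set $Z_t=2$ if $t$ is a hit, $Z_t=0$ if $t$ is a miss, and $Z_t=1$ otherwise. Then $\E[Z_t\mid\xi_1,\ldots,\xi_{t-1}]=1$, so $\E\prod_tZ_t=1$. If $t$ is a miss, \eqref{eq:one-term} shows that every $z'\in\mcL\cap\Lambda_\xi$ has $z'_t\in\ell_{\xi_t}\cap\ell_{-\xi_t}=\{0\}$. Hence every $\xi\in\mcA_c(\mcL)$ has $c$ hits and no misses, and $\prod_tZ_t=2^c$ for such $\xi$. This proves \eqref{eq:kraft}.
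\end{proof}

\subsection{Reduction to principal minors}
We first pass to one-dimensional intersections.

\begin{lemma}\label{lem:reduce}
For every Lagrangian $\mcL$ and every $c\ge2$, there is a Lagrangian $\mcL'$ with $\mcA_c(\mcL)\subset\mcA_{c-1}(\mcL')$.
\end{lemma}

\begin{proof}
We may assume that $\mcA_c(\mcL)$ is nonempty. For $\xi\in\mcA_c(\mcL)$ write $K_\xi=\mcL\cap\Lambda_\xi$ and $K_{\xi,i}=\{z\in K_\xi:z_i=0\}$. Since $K_\xi$ contains a full vector, each $K_{\xi,i}$ has dimension $c-1\ge1$. The form $\omega$ is nondegenerate, so we can choose $w\in\C^{2n}$ such that $w^\perp=\{z:\omega(z,w)=0\}$ contains none of these finitely many subspaces. Then $\mcL\not\subset w^\perp$, so $w\notin\mcL$, and
\[
 \mcL'=(\mcL\cap w^\perp)+\C w
\]
is Lagrangian.

Let $\xi\in\mcA_c(\mcL)$, and let $z=z'+\alpha w\in\mcL'\cap\Lambda_\xi$ with $z'\in\mcL\cap w^\perp$. For every $y\in K_\xi$ we have $0=\omega(y,z)=\alpha\,\omega(y,w)$, which forces $\alpha=0$. Therefore $\mcL'\cap\Lambda_\xi=K_\xi\cap w^\perp$. This space has dimension $c-1$ and differs from every $K_{\xi,i}$, so it is contained in none of them. A complex vector space is not a finite union of proper subspaces, so it contains a full vector.
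\end{proof}

\begin{definition}\label{def:critical}
Let $\Gamma$ be a complex symmetric $n\times n$ matrix, and write $\Gamma_S$ for its principal submatrix on $S\subset\{1,\ldots,n\}$. The set $S$ is \emph{critical} if $\ker\Gamma_S$ is one-dimensional and a vector $u$ spanning it, extended by zero, satisfies
\[
 u_i\ne0\quad\text{for }i\in S,\qquad (\Gamma u)_i\ne0\quad\text{for }i\notin S .
\]
\end{definition}

\begin{lemma}\label{lem:minors}
For every Lagrangian $\mcL$ there is a complex symmetric $n\times n$ matrix with exactly $|\mcA_1(\mcL)|$ critical sets.
\end{lemma}

\begin{proof}
Take $\xi^0$ from Lemma~\ref{lem:reveal}, and use the coordinates
\[
 u_i=p_i-\xi_i^0x_i,\qquad v_i=x_i+\xi_i^0p_i .
\]
A direct computation gives $u^\T v'-v^\T u'=-2\omega(z,z')$. Since $\mcL$ meets $\Lambda_{\xi^0}=\{u=0\}$ trivially, it is a graph $\{v=\Gamma u\}$. Since it is isotropic, $\Gamma$ is symmetric. For $\xi\in\{\pm1\}^n$ let $S=\{i:\xi_i\ne\xi_i^0\}$. Then
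\[
 \Lambda_\xi=\{v_i=0\text{ for }i\in S,\ \ u_i=0\text{ for }i\notin S\}.
\]
Thus $\mcL\cap\Lambda_\xi$ consists of the vectors $(u,\Gamma u)$ with $u\in\ker\Gamma_S$ extended by zero. It follows that $\xi\in\mcA_1(\mcL)$ exactly when $S$ is critical.
\end{proof}

\section{Counting critical sets}\label{sec:hodge}

\subsection{Statement of the bound}
This section proves the main step.

\begin{theorem}\label{thm:critical}
A complex symmetric $n\times n$ matrix has at most $\binom n{\lfloor n/2\rfloor}$ critical sets.
\end{theorem}

\begin{remark}
The matrix may have other vanishing principal minors, of any corank. The quartic below can therefore have further singularities, including nonisolated ones. The argument looks only at neighborhoods of the points that come from critical sets, and needs no information about the others.
\end{remark}

\subsection{Inputs from Hodge theory}
We use three classical results. Fix an even integer $N\ge4$ and put $m=N-2$. The first result describes the cohomology of a smooth quartic in $\CP^{N-1}$. Let $\Omega$ be the contraction of the standard volume form on $\C^N$ with the vector field $\sum_iy_i\partial_{y_i}$.

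\begin{theorem}[{Griffiths \cite{Gri69}; see \cite[Chapter~6]{Voi03}}]\label{thm:griffiths}
Let $X=\{R=0\}\subset\CP^{N-1}$ be a smooth quartic and let $0\le q\le m$. The map $B\mapsto\operatorname{Res}(B\,\Omega/R^{q+1})$ induces an isomorphism from the part of degree $4(q+1)-N$ of $\C[y]/(\partial R/\partial y_i)_i$ onto the primitive part of $H^{m-q,q}(X)$.
\end{theorem}

Next, let $\Delta\subset\C$ be a disk around $0$, let $\mcX\subset\CP^{N-1}\times\Delta$ be a family of hypersurfaces, and let $\pi:\mcX\to\Delta$ be the projection. Assume that the fibers $X_t$ are smooth for $t\ne0$. Let $P\in X_0$ be a smooth point of $\mcX$ and an isolated critical point of $\pi$. The \emph{Milnor fiber} $Y_P$ is the intersection of $X_t$ with a small ball around $P$, where $t\ne0$ is sufficiently small. We say that $P$ has \emph{type $A_k$} if
\[
 \pi=w_0^{k+1}+w_1^2+\cdots+w_m^2
\]
in some local holomorphic coordinates on $\mcX$. We write $F$ for Hodge filtrations.

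\begin{theorem}[{Schmid \cite{Sch73}, Steenbrink \cite{Ste77a,Ste77b}; see \cite[Chapters~11 and~12]{PS08}}]\label{thm:limit}
In this setting the following statements hold.
\begin{enumerate}
\item[(1)] The space $H^m(X_t;\Q)$ carries the limit mixed Hodge structure. If a finite group acts on $\mcX$ and preserves $\pi$, then it preserves this structure, and the graded piece $\Gr_F^p$ is isomorphic to $H^{p,m-p}(X_t)$ as a representation.
\item[(2)] The space $H^m(Y_P;\Q)$ carries a mixed Hodge structure for which the restriction map $H^m(X_t;\Q)\to H^m(Y_P;\Q)$ is a morphism of mixed Hodge structures.
\item[(3)] If $P$ has type $A_k$, then, since $m$ is even, $H^m(Y_P;\Q)$ is pure of type $(m/2,m/2)$ and the intersection form on $H_m(Y_P;\Q)$ is nondegenerate.
\end{enumerate}
\end{theorem}

These results are usually stated for smooth $\mcX$. Resolving the singularities of $\mcX$ changes nothing over $\Delta\setminus\{0\}$ or near $P$, so that assumption is harmless. The equivariant statement in (1) is Schmid's theorem applied to each isotypic summand. The map in (2) goes from the hypercohomology of the complex of nearby cycles to its stalk at $P$, and requires nothing of the other points of $X_0$; see also \cite{Sai90}. The form in (3) is, up to sign, the Cartan matrix of type $A_k$.

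The last result computes the action of a symmetry group on a Milnor fiber.

\begin{theorem}[Wall \cite{Wal80}]\label{thm:wall}
Let a finite group act linearly on $\C^{m+1}$ and preserve a holomorphic germ $f$ with an isolated critical point at $0$. Then the $m$-th complex cohomology of the Milnor fiber is isomorphic, as a representation, to
\[
 \bigl(\C\{w\}/(\partial f/\partial w_i)_i\bigr)\,dw_0\wedge\cdots\wedge dw_m .
\]
\end{theorem}

All characters below are real, so there is no need to distinguish a representation from its dual.

\subsection{Construction of the family of quartics}

\begin{construction}\label{con:quartic}
Let $n\ge3$, and let $\Gamma$ be a complex symmetric $n\times n$ matrix with at least one critical set. For each critical set $S$, fix a vector $u^S$ as in Definition~\ref{def:critical}.

If $n$ is even, use the $N=n$ variables $y_1,\ldots,y_n$. If $n$ is odd, add a variable $y_0$, so that $N=n+1$. Put
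\[
 Q_0(y)=\sum_{i,j=1}^n\Gamma_{ij}y_i^2y_j^2,\qquad
 Q=\begin{cases}Q_0,&n\text{ even},\\ Q_0+y_0^4,&n\text{ odd},\end{cases}
 \qquad R(y)=\sum_ic_iy_i^4 .
\]
The last sum is over all $N$ variables. We choose all $c_i\ne0$, in such a way that $\sum_{i\in S}c_i(u_i^S)^2\ne0$ for every critical set $S$. The quartic $\{R=0\}$ is smooth, so all but finitely many members of the pencil spanned by $Q$ and $R$ are smooth. Let
\[
 \mcX=\{(y,t)\in\CP^{N-1}\times\Delta:\ Q(y)=tR(y)\},
\]
with $\Delta$ so small that $X_t$ is smooth for $t\ne0$.

The group $G=\{\pm1\}^N$ acts on $\mcX$ by changing the signs of the $y_i$, and it preserves $\pi$. Let $\chi(g)=\prod_ig_i$. For a critical set $S$, let $O_S\subset\CP^{N-1}$ be the set of points having a representative with
\[
 y_i^2=u_i^S\quad\text{for }i\in S,\qquad y_i=0\quad\text{for all other }i .
\]
Each $O_S$ is a single $G$-orbit. Different critical sets give disjoint orbits, since $S$ is the support of the points of $O_S$.
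\end{construction}

We compute the multiplicity of $\chi$ first at the points of $O_S$, and then on a smooth fiber.

\begin{lemma}\label{lem:local}
Let $S$ be critical and $P\in O_S$. Then $P$ lies in $X_0$, is a smooth point of $\mcX$, and has type $A_1$ if $n$ is even and type $A_3$ if $n$ is odd. If $G_P$ is the stabilizer of $P$, then $\chi|_{G_P}$ has multiplicity $2^{N-n}$ in $H^m(Y_P;\C)$.
\end{lemma}

\begin{proof}
\noindent\textbf{Step 1: the Hessian.}
Write $u=u^S$, and let $y$ be a representative of $P$ as above. For $1\le i,j\le n$, the derivatives of $Q_0$ at $y$ are
\[
 \partial_iQ_0=4y_i(\Gamma u)_i,\qquad
 \partial_i\partial_jQ_0=4\delta_{ij}(\Gamma u)_i+8\Gamma_{ij}y_iy_j .
\]
We have $(\Gamma u)_i=0$ for $i\in S$ and $y_i=0$ for $i\notin S$. Hence the gradient vanishes, and so does $Q_0(y)=u^\T\Gamma u$. The Hessian is block diagonal, with blocks
\[
 8\,D\,\Gamma_S\,D\qquad\text{and}\qquad 4\operatorname{diag}\bigl((\Gamma u)_i\bigr)_{i\notin S},
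\]
where $D=\operatorname{diag}(y_i)_{i\in S}$ is invertible. Since $S$ is critical, the second block is invertible, and the kernel of the first is spanned by $(u_i/y_i)_{i\in S}=(y_i)_{i\in S}$. So the kernel of the Hessian of $Q_0$ in the variables $y_1,\ldots,y_n$ is the radial line.

\smallskip
\noindent\textbf{Step 2: the type.}
Fix $j\in S$, and use the affine chart in which the $j$-th coordinate is held equal to $y_j$. This chart is transverse to the radial line, so $Q_0$ has a nondegenerate critical point in the remaining $n-1$ variables. By the holomorphic Morse lemma, near $P$ we have
\[
 Q=w_1^2+\cdots+w_{n-1}^2\quad(n\text{ even}),\qquad
 Q=y_0^4+w_1^2+\cdots+w_{n-1}^2\quad(n\text{ odd}).
\]
By the choice of the $c_i$, we have $R(P)\ne0$. Thus $\mcX$ is locally the graph of $t=Q/R$, and in particular it is smooth at $P$. Replacing $w_i$ by $w_iR^{-1/2}$ and $y_0$ by $y_0R^{-1/4}$ puts $\pi=Q/R$ in the same normal form as $Q$. This gives the stated types. It also shows that the quotient algebra in Theorem~\ref{thm:wall} has basis $1$ if $n$ is even, and basis $1,y_0,y_0^2$ if $n$ is odd.

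\smallskip
\noindent\textbf{Step 3: the character.}
The group $G_P$ consists of the $g$ that are constant on $S$. The element $(-1,\ldots,-1)$ acts trivially on $\CP^{N-1}$, and $\chi$ equals $1$ on it because $N$ is even. It is therefore enough to consider those $g$ that equal $1$ on $S$. They act linearly on our chart, centered at $P$, with determinant $\chi(g)$. By Theorem~\ref{thm:wall}, they act on $H^m(Y_P;\C)$ by the character $\chi(g)$ if $n$ is even, and by the three characters
\[
 \chi(g),\qquad g_0\chi(g),\qquad \chi(g)
\]
if $n$ is odd. Since $g_0$ can take either value, the multiplicity of $\chi$ is $1$ in the first case and $2$ in the second.
\end{proof}

\begin{lemma}\label{lem:global}
For $t\in\Delta\setminus\{0\}$, the character $\chi$ has multiplicity $\binom N{N/2}$ in $H^{m/2,m/2}(X_t)$.
\end{lemma}

\begin{proof}
The smooth members of the pencil form a connected family on which $G$ acts fiberwise. The multiplicity is constant in this family, so we may compute it on $\{R=0\}$. The nonprimitive part of the cohomology is spanned by a power of the hyperplane class. It is $G$-invariant and does not contribute.

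Apply Theorem~\ref{thm:griffiths} with $q=m/2$, for which $4(q+1)-N=N$. The primitive part has a basis indexed by the monomials $\prod_iy_i^{k_i}$ with $k_i\in\{0,1,2\}$ and $\sum_ik_i=N$. Since $g^*\Omega=\chi(g)\Omega$ and $R$ is invariant, $g$ multiplies the corresponding class by $\chi(g)\prod_ig_i^{k_i}$. This character equals $\chi$ exactly when every $k_i$ is $0$ or $2$. In that case $N/2$ of the exponents equal $2$, which gives $\binom N{N/2}$ monomials.
\end{proof}

\subsection{Vanishing cycles and the proof of the bound}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
Two sets $S$ and $S'=S\cup\{i\}$, with $i\notin S$, cannot both be critical. Indeed, their kernel vectors would satisfy
\[
 0=u^\T\Gamma u'=(u')^\T\Gamma u=u_i'(\Gamma u)_i\ne0 .
\]
So there are at most $2^{n-1}$ critical sets, which proves the theorem for $n\le2$.

Let $n\ge3$, let $s\ge1$ be the number of critical sets, and use Construction~\ref{con:quartic}. Let $O$ be the union of the orbits $O_S$. Choose disjoint small balls around the points of $O$ that are permuted by $G$, and then a small $t\ne0$. The Milnor fibers $Y_P$, $P\in O$, are disjoint subsets of $X_t$, and the restriction map
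\[
 \operatorname{res}:H^m(X_t;\Q)\longrightarrow V:=\bigoplus_{P\in O}H^m(Y_P;\Q)
\]
is $G$-equivariant.

\smallskip
\noindent\textbf{Step 1: the restriction map is onto.}
The dual map $\bigoplus_PH_m(Y_P;\Q)\to H_m(X_t;\Q)$ preserves intersection numbers. Cycles in different Milnor fibers do not meet, so the form on the direct sum is block diagonal. It is nondegenerate by Theorem~\ref{thm:limit}(3). A class in the kernel of the dual map has zero intersection with every class in the direct sum, and hence is zero. Therefore $\operatorname{res}$ is surjective.

\smallskip
\noindent\textbf{Step 2: only the middle Hodge piece is used.}
Give $H^m(X_t;\Q)$ the limit mixed Hodge structure. By Theorem~\ref{thm:limit}(2) and (3), $\operatorname{res}$ is a morphism of mixed Hodge structures whose target is pure of type $(m/2,m/2)$. Such morphisms are strict for the Hodge filtration \cite[Th\'eor\`eme~2.3.5]{Del71}. Thus $\operatorname{res}$ induces a $G$-equivariant surjection
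\begin{equation}\label{eq:surjection}
 \Gr_F^{m/2}H^m(X_t;\C)\longrightarrow V\otimes\C .
\end{equation}

\smallskip
\noindent\textbf{Step 3: comparison of multiplicities.}
The summand of $V\otimes\C$ belonging to $O_S$ is induced from the representation $H^m(Y_P;\C)$ of $G_P$, for any $P\in O_S$. By Frobenius reciprocity and Lemma~\ref{lem:local}, it contains $\chi$ with multiplicity $2^{N-n}$. By Theorem~\ref{thm:limit}(1) and Lemma~\ref{lem:global}, the left side of \eqref{eq:surjection} contains $\chi$ with multiplicity $\binom N{N/2}$. Hence
\[
 2^{N-n}s\le\binom N{N/2}.
\]
For even $n$ this is the assertion. For odd $n$, use $\binom{n+1}{(n+1)/2}=2\binom n{\lfloor n/2\rfloor}$.
\end{proof}

\section{Singularity bounds and the Wegner estimate}\label{sec:applications}

Lemma~\ref{lem:minors} and Theorem~\ref{thm:critical} bound $|\mcA_1(\mcL)|$. By Lemma~\ref{lem:reduce} and induction on $c$, we obtain
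\begin{equation}\label{eq:each-c}
 |\mcA_c(\mcL)|\le\binom n{\lfloor n/2\rfloor}
 \qquad\text{for every Lagrangian }\mcL\subset\C^{2n}\text{ and every }c\ge1 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Lemma~\ref{lem:model} with the case $c=1$ of \eqref{eq:each-c}.
\end{proof}

\subsection{Kernel vectors with few zeros}
For $h\ge0$ put
\[
 \varphi(h)=\frac{1+\frac12\log_2(h+1)}{\sqrt{h+1}} .
\]
This function is decreasing on $[1,\infty)$. The following proposition uses only the identity \eqref{eq:orthogonality}.

\begin{proposition}\label{prop:family}
Let $\mcA\subset\{\pm1\}^h$. Suppose that there are vectors $x^\sigma\in(\C\setminus\{0\})^h$, $\sigma\in\mcA$, such that
\[
 \sum_{i=1}^h(\sigma_i-\tau_i)\,x_i^\sigma x_i^\tau=0\qquad\text{for all }\sigma,\tau\in\mcA .
\]
Then $|\mcA|\le\varphi(h)\,2^h$.
\end{proposition}

\begin{proof}
The case $h=0$ is trivial. For $h\ge1$, the vectors $(x^\sigma,D_\sigma x^\sigma)\in\Lambda_\sigma$ are full and span an isotropic subspace. Let $\mcL$ be a Lagrangian subspace containing it. Then $\mcA\subset\bigcup_c\mcA_c(\mcL)$. Put $J=\lfloor\frac12\log_2(h+1)\rfloor$, and recall that $\binom h{\lfloor h/2\rfloor}\le2^h/\sqrt{h+1}$. Using \eqref{eq:each-c} for $c\le J$ and \eqref{eq:kraft} for $c>J$, we get
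\[
 2^{-h}|\mcA|\le\frac J{\sqrt{h+1}}+2^{-J-1}\le\varphi(h).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By increasing $C$ we may assume that $\nu\ge2$. Take the following independent objects: two copies $\xi^+,\xi^-$ of the random vector, a uniform $\sigma\in\{\pm1\}^n$, and a set $T_0$ containing each index independently with probability $1/(k+1)$. We realize $\xi$ by setting $\xi_i=\xi_i^+$ if $\sigma_i=1$ and $\xi_i=\xi_i^-$ otherwise. Let
\[
 T=\{i\in T_0:\xi_i^+\ne\xi_i^-\}.
\]
Let $\mcE$ be the event in the theorem, and let $\mcE'$ be the event that $\ker M(\xi)$ contains a vector with no zeros in $T$. The set $T_0$ is independent of $\xi$, and it misses any given set of at most $k$ indices with probability at least $1/e$. Hence
\[
 \P[\mcE]\le e\,\P[\mcE'].
\]

Condition on $\xi^+,\xi^-,T_0$ and the signs outside $T$. The signs in $T$ remain uniform. For each choice $\sigma$ of these signs for which $\mcE'$ holds, pick a corresponding kernel vector $u^\sigma$. Fix numbers $b_i\ne0$ with $b_i^2=(\xi_i^+-\xi_i^-)/2$, and put $x_i^\sigma=b_i\,a_i^\T u^\sigma$ for $i\in T$. By \eqref{eq:orthogonality}, these vectors satisfy the hypothesis of Proposition~\ref{prop:family}. So the conditional probability of $\mcE'$ is at most $\varphi(|T|)$.

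Since $\P[\xi_i^+\ne\xi_i^-]\ge\rho$, the variable $|T|$ is a sum of independent indicators with mean at least $\nu$. Chebyshev's inequality gives $\P[|T|<\nu/2]\le4/\nu$. Therefore
\[
 \P[\mcE]\le e\Bigl(\frac4\nu+\varphi(\nu/2)\Bigr)\le C\,\frac{\log(2+\nu)}{\sqrt\nu}.\qedhere
\]
\end{proof}

\subsection{Lattice operators}
We use the following result. It is stated in \cite[Theorem~1]{GN26} for the Dirichlet Laplacian, and its extension to general $A$ is recorded in \cite[Section~1.4(1)]{GN26}.

\begin{theorem}[Ganguly and Nachmias]\label{thm:support}
Let $d,L$ and $A$ be as in Corollary~\ref{cor:lattice}, let $\delta\ne0$ be real, and let $\omega$ have independent uniform entries in $\{0,1\}$. With probability at least $1-C_dL^{-1}$, every eigenvector of $A+\delta D_\omega$ vanishes on at most $C_dL^{d-1/8}(\log L)^d$ sites.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:lattice}]
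With $\omega_i=(1+\xi_i)/2$ we have $A+\lambda D_\xi=(A-\lambda I)+2\lambda D_\omega$, so Theorem~\ref{thm:support} applies. Use Theorem~\ref{thm:general} with $M=(A-EI)/\lambda$, the standard basis vectors $a_i$, and
\[
 n=L^d,\qquad\rho=\tfrac12,\qquad k=\lfloor C_dL^{d-1/8}(\log L)^d\rfloor .
\]
Then $c_dL^{1/8}(\log L)^{-d}\le\nu\le L^d$ for some $c_d>0$. Adding the two exceptional probabilities gives the stated bound.
\end{proof}

\subsection{Wegner estimate for delocalized states}
We first record a stable form of Proposition~\ref{prop:family}.

\begin{lemma}\label{lem:stable}
For every integer $h\ge1$ and every $K\ge1$ there is $\eta=\eta(h,K)>0$ with the following property. Let $\mcA\subset\{\pm1\}^h$, and suppose that there are vectors $x^\sigma\in\C^h$, $\sigma\in\mcA$, with
\[
 K^{-1}\le|x_i^\sigma|\le K,\qquad
 \Bigl|\sum_{i=1}^h(\sigma_i-\tau_i)\,x_i^\sigma x_i^\tau\Bigr|\le\eta
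\]
for all indices and all $\sigma,\tau\in\mcA$. Then $|\mcA|\le\varphi(h)2^h$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $\eta\to0$. There are finitely many sets $\mcA$, so we may assume that they all use the same one. Along a subsequence the vectors $x^\sigma$ converge. The limits have no zero coordinates and satisfy the exact identity, contradicting Proposition~\ref{prop:family}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wegner}]
Put
\[
 h=\lfloor1/(4\theta)\rfloor,\qquad K=\max\{\kappa^{-1},\theta^{-1/2}\},\qquad\varepsilon=\eta(h,K)/2 .
\]
Let $T$ be a uniform $h$-element subset of $\{1,\ldots,n\}$, independent of $\xi$. Let $\mcE$ be the event in the theorem. Let $\mcE'$ be the event that some real unit eigenvector $u$, with eigenvalue within $\varepsilon\lambda/n$ of $E$, satisfies
\begin{equation}\label{eq:flat}
 K^{-1}\le\sqrt n\,|u_i|\le K\qquad\text{for all }i\in T .
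\end{equation}
A unit vector has at most $\theta n$ coordinates with $\sqrt n\,|u_i|>\theta^{-1/2}$. An eigenvector witnessing $\mcE$ therefore violates the inequalities in \eqref{eq:flat} on at most $2\theta n$ indices. The set $T$ meets these indices with probability at most $2\theta h\le1/2$. Hence $\P[\mcE]\le2\P[\mcE']$.

Condition on $T$ and on the signs outside $T$. For each choice $\sigma$ of the remaining signs for which $\mcE'$ holds, pick a witnessing eigenpair $(E_\sigma,u^\sigma)$, and let $x^\sigma$ be the restriction of $\sqrt n\,u^\sigma$ to $T$. By symmetry of the matrices,
\[
 \Bigl|\sum_{i\in T}(\sigma_i-\tau_i)\,x_i^\sigma x_i^\tau\Bigr|
 =\frac n\lambda\,|E_\sigma-E_\tau|\,\bigl|(u^\sigma)^\T u^\tau\bigr|\le2\varepsilon=\eta(h,K).
\]
Lemma~\ref{lem:stable} gives $\P[\mcE']\le\varphi(h)$. Since $1/(4\theta)\le h+1\le1/(2\theta)$, we conclude that $\P[\mcE]\le C\sqrt\theta\,\log(1/\theta)$.
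\end{proof}

\appendix

\section{Sharpness and the role of the hypotheses}\label{app:examples}

\subsection{Equality in the diagonal model}
Let $A=2I+t\mathbf 1\mathbf 1^\T$, where $\mathbf 1$ is the all-ones vector. Any kernel vector of $A+D_\xi$ is a multiple of $((2+\xi_i)^{-1})_i$, which has no zeros. This vector lies in the kernel exactly when
\[
 0=1+t\sum_i\frac1{2+\xi_i}=1+\frac t3\Bigl(2n-\sum_i\xi_i\Bigr).
\]
For a suitable real $t$, this holds precisely on a middle layer of the cube. So Theorem~\ref{thm:main} is sharp for every $n$, already for real matrices of the form \eqref{eq:diagonal}.

\subsection{Hermitian matrices}
Let $n$ be even and $A_{jk}=\mathrm i\operatorname{sgn}(j-k)$, where $\mathrm i^2=-1$. This matrix is Hermitian. For $u\in\C^n$ put
\[
 w_j=\sum_{k\le j}u_k-\sum_{k>j}u_k,\qquad0\le j\le n .
\]
This identifies $\C^n$ with the sequences satisfying $w_n=-w_0$. We have $u_j=(w_j-w_{j-1})/2$ and $(Au)_j=\mathrm i(w_j+w_{j-1})/2$. The equation $(A+D_\xi)u=0$ therefore reads $w_j=-\mathrm i\,\xi_jw_{j-1}$ for all $j$. It has a nonzero solution exactly when $(-\mathrm i)^n\prod_j\xi_j=-1$, which holds for half of all $\xi$. In that case the kernel is one-dimensional, and $u_j=-(1+\mathrm i\xi_j)w_{j-1}/2$ has constant modulus. Thus Theorems~\ref{thm:main}, \ref{thm:general} and \ref{thm:wegner} all fail for Hermitian matrices.

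\subsection{Many zeros, and positive characteristic}
For $A=I$, the kernel of $A+D_\xi$ contains the indicator of $\{i:\xi_i=-1\}$. With high probability this vector has $(1/2+o(1))n$ zeros, so some restriction on $k$ is necessary in Theorem~\ref{thm:general}.

Finally, over $\mathbb F_p$ with $p$ a fixed odd prime, the $1\times1$ matrix $\sum_i\xi_i$ vanishes with probability tending to $1/p$. Any proof of Theorem~\ref{thm:main} must therefore use characteristic zero.

\end{document}
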